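\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\cb}{\mathbf{c}}
\newcommand{\db}{\mathbf{d}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ti}{\tilde{\iota}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{\colon}
\newcommand{\full}{\mathrm{ft}}
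\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Algebraic braids and roots of full twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A formal loop in the regular orbit space of a finite Coxeter group determines a conjugacy class in the braid group. The braids which arise are called algebraic, and in type $A$ they include the braids of plane curve singularities. Jakob, Kamgarpour, Le and Trinh recently described the pure ones. We classify algebraic braids in all finite Coxeter types: a braid is algebraic exactly when it has a positive power conjugate to a product of nested full twists, with positive exponents on the proper parabolic factors. We also prove that each root valuation stratum is homotopy equivalent to a component of the topological free loop space, so that it is a classifying space for the centralizer of its braid. The main tool is a fixed point theorem for simplicial arrangements. No case-by-case arguments are used.
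\end{abstract}

\maketitle
\tableofcontents

\section{Which braids are algebraic?} \label{sec:intro}

In \cite{JKLT}, Jakob, Kamgarpour, Le and Trinh showed that a pure braid coming from a Laurent series is a product of full twists along a chain of parabolic subgroups. Puiseux series give roots of such products. We prove that they give \emph{all} the roots, and that every braid commuting with such a root comes from a family of Puiseux series. For finite Coxeter groups this solves the problem of classifying algebraic braids. The problem was suggested by Ng\^o and studied in Trinh's thesis \cite{Trinh}, and its non-pure case is left for future work in \cite{JKLT}.

This chapter states the results and compares them with earlier ones. It assumes only some acquaintance with Coxeter groups and their braid groups. The proofs occupy the remaining chapters, where the one substantial input is Deligne's work on galleries in simplicial arrangements.

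\subsection{The braid of a formal loop} \label{subsec:formal}

Let $(W,S)$ be a nontrivial finite Coxeter system. Let $V_\R$ be its Euclidean reflection representation, with complexification $V$. Write $\AC$ for the set of reflecting hyperplanes, and choose a real equation $\al_H$ for each $H \in \AC$. Set
\[ M = \{z \in V \mid \al_H(z) \ne 0 \text{ for all } H\}, \qquad X = M/W. \]
The braid group is $B = \pi_1(X)$ and the pure braid group is $P = \pi_1(M)$. For $I \subset S$, the \emph{full twist} $\full_I \in P$ is the square of the positive lift of the longest element of $W_I$. We write $\full = \full_S$.

A \emph{formal loop} is a $\C(\!(t)\!)$-point of $X$. It lifts, uniquely up to $W$, to a Puiseux series $\gamma = \sum_\nu \gamma_\nu t^\nu$ with coefficients in $V$. This series determines an element $w \in W$ and a function $r \co \AC \to \Q$, by
\begin{equation} \label{eq:datum} w \gamma_\nu = e^{2\pi i \nu} \gamma_\nu \quad \text{for all } \nu, \qquad r(H) = \val \al_H(\gamma). \end{equation}
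The pair $(w,r)$ is the \emph{root valuation datum} of Goresky, Kottwitz and MacPherson \cite{GKM}. Truncate $\gamma$ at high order and let $t$ run once around a small circle. The result is a loop in $X$, and hence a conjugacy class in $B$. Elements of these classes are called \emph{algebraic braids}.

Which pairs $(w,r)$ occur is a matter of linear algebra. Given any $r \co \AC \to \Q$, let $\nu_1 < \dots < \nu_k$ be its values, and put
\[ L_0 = 0, \qquad L_j = \bigcap_{r(H) > \nu_j} H \subset V_\R, \qquad V_j = (L_j \cap L_{j-1}^\perp) \otimes \C. \]
Thus $L_k = V_\R$ and $V = \bigoplus V_j$. Call $r$ \emph{flagged} if $r(H) = \nu_j$ implies $H \not\supset L_j$. When $r$ is flagged and $w$-invariant, the \emph{space of leading terms} is
\begin{equation} \label{eq:leading}
\begin{aligned}
\SC(w,r) &= \SC_1 \times \dots \times \SC_k, \\
\SC_j &= \{x \in V_j \mid wx = e^{2\pi i \nu_j} x, \text{ and } \al_H(x) \ne 0 \text{ whenever } r(H) = \nu_j \}.
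\end{aligned}
\end{equation}
Otherwise we let $\SC(w,r)$ be empty. Call $(w,r)$ \emph{realizable} if $\SC(w,r) \ne \emptyset$.

\begin{prop} \label{prop:easy} The data of formal loops are the realizable pairs. Two formal loops give conjugate braids if and only if their data are conjugate under $W$. \end{prop}

This is the easy part of the story. The first sentence goes back to \cite{GKM}, and the fact that the braid depends only on the datum is in \cite{JKLT}. For the converse one notes that \emph{every} braid $\beta$ has a datum $(\bar\beta, r_\beta)$. Here $\bar\beta$ is its image in $W$, and $r_\beta(H)$ is the winding number of a pure power $\beta^n$ around $H$, divided by $n$.

\subsection{Recognizing an algebraic braid}

Proposition \ref{prop:easy} labels the algebraic conjugacy classes, but does not say how they sit among the others. The datum alone cannot tell: a commutator of pure braids has the same datum as the identity. Our first main result is a criterion stated entirely inside the group $B$.

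\begin{defn} A \emph{nested twist} is a braid of the form
\begin{equation} \label{eq:nested} \full_{I_0}^{d_0}\, \full_{I_1}^{d_1} \cdots \full_{I_{k-1}}^{d_{k-1}}, \qquad S = I_0 \supsetneq I_1 \supsetneq \dots \supsetneq I_{k-1} \ne \emptyset, \end{equation}
where $d_0$ is any integer and $d_1, \dots, d_{k-1}$ are positive integers. \end{defn}

\begin{thm} \label{thm:roots} For $\beta \in B$ the following are equivalent.
\begin{enumerate}
\item The braid $\beta$ is algebraic.
\item Some positive power of $\beta$ is algebraic.
\item Some positive power of $\beta$ is conjugate to a nested twist.
\end{enumerate}
\end{thm}

That (1) implies (2) is seen by substituting $t^n$ for $t$, and the equivalence of (2) and (3) is the description of pure algebraic braids in \cite{JKLT}. The new implication is from (2) to (1), which turns an abstract root in a group into a Puiseux series. In type $A$ one can approach it through cabling and Nielsen--Thurston theory, see \cite{EN, Gon}. Condition (3) will look familiar from the good elements of Geck--Michel \cite{GM} and He--Nie \cite{HN}. The latter authors start from eigenvectors and produce a braid, while we must start from an arbitrary root and produce the eigenvectors.

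Together with Proposition \ref{prop:easy}, the theorem reduces root extraction to a finite problem.

\begin{cor} Let $\beta$ be algebraic with datum $(w,r)$, and let $n \ge 1$. The conjugacy classes of braids whose $n$-th power is conjugate to $\beta$ correspond bijectively to the $W$-orbits of realizable pairs $(u,r')$ such that $(u^n, nr')$ is conjugate to $(w,r)$. \end{cor}

\begin{ex} \label{ex:B2} Let $W$ have type $B_2$, with braid generators $\sigma_1, \sigma_2$, so that $\full = (\sigma_1\sigma_2)^4$. If $r$ is constant, its value can be any element of $\frac14\Z$. Otherwise $L_1$ is a reflecting line, and $\nu_1 < \nu_2$ are any elements of $\frac12 \Z$. The algebraic braids are therefore the conjugates of
\[ (\sigma_1\sigma_2)^a, \qquad (\sigma_1\sigma_2)^{2a}\sigma_1^b, \qquad (\sigma_1\sigma_2)^{2a}\sigma_2^b \qquad (a, b \in \Z,\ b > 0). \]
The braid $\sigma_1^{-1}$ is not algebraic, since its function $r$ is not flagged. \end{ex}

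\subsection{Formal loops versus topological loops}

Let $W_{w,r}$ be the stabilizer in $W$ of a realizable pair. The Puiseux series with datum $(w,r)$ form the product of $\SC(w,r)$ with a vector space of non-leading coefficients. So the corresponding \emph{root valuation stratum} of formal loops deformation retracts onto the manifold $\SC(w,r)/W_{w,r}$. Evaluation on a small circle gives a map, well defined up to homotopy,
\[ \lambda \co \SC(w,r)/W_{w,r} \longrightarrow \Lambda X \]
to the space of all continuous loops in $X$. A formula is given in \S\ref{subsec:standard}.

\begin{thm} \label{thm:loops} Let $\beta$ be an algebraic braid with datum $(w,r)$. Then $\lambda$ is a homotopy equivalence onto the component of $\Lambda X$ determined by $\beta$. The space $\SC(w,r)/W_{w,r}$ is aspherical, and its fundamental group is the centralizer $Z_B(\beta)$. In particular there is an exact sequence
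\[ 1 \to \prod_{j=1}^k \pi_1(\SC_j) \to Z_B(\beta) \to W_{w,r} \to 1. \]
\end{thm}

\begin{ex} In Example \ref{ex:B2}, the centralizer of $(\sigma_1\sigma_2)^{2a}\sigma_1^b$ is the fundamental group of $(\C^\times/\pm 1)^2$, namely $\Z^2$.

For a ramified example in type $A_3$, take the four conjugates of $t^{3/2} + t^{7/4}$. Here $w$ is a $4$-cycle, and $\beta^4$ is conjugate to the nested twist $\full^6 \sigma_1^2 \sigma_3^2$. Both $\SC_1$ and $\SC_2$ are punctured lines, and $W_{w,r} = \langle w \rangle$ acts on them by scalars. The centralizer is $\Z^2$ once more. \end{ex}

We now compare with what was known. When $r$ is constant, $\beta$ is a root of a power of $\full$. In that case our two theorems are the lift to braid groups of Springer's theory of regular elements. This was asked for in \cite{BM, BDM} and proven by Bessis \cite[\S 12]{Bessis}, using the dual braid monoid and the Lyashko--Looijenga map; Garnier \cite{Garnier} extended it to all complex reflection groups. In type $A$, centralizers of arbitrary braids were described by Gonz\'alez-Meneses and Wiest \cite{GW} using surfaces. Fundamental groups of spaces like \eqref{eq:leading} are studied in \cite{BDR, DRY} under the name of twisted local wild mapping class groups. To our knowledge, neither theorem was known for non-constant $r$ in general type.

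\subsection{Roots of the full twist in a simplicial arrangement}

Why not simply apply Bessis' theorem one level at a time? The trouble is that the arrangement induced on $V_j$ is usually not a reflection arrangement. It is however \emph{simplicial}, meaning that its chambers are open simplicial cones, and this turns out to be enough.

Let $M$ be the complexified complement of any simplicial arrangement in a Euclidean space. Let $\tM$ be its universal cover, and let $\varphi_\theta$ be the flow on $\tM$ which lifts $z \mapsto e^{i\pi\theta}z$. The full twist is $\varphi_2$.

\begin{thm} \label{thm:fixed} Let $\beta \co \tM \to \tM$ lift an orthogonal symmetry of the arrangement. Suppose that $\beta^n = \varphi_m$ for some integers $m$ and $n \ge 1$. Then
\[ \{ z \in \tM \mid \beta z = \varphi_{m/n} z \} \]
is nonempty and contractible. \end{thm}

For $\beta = 1$ this is Deligne's theorem that $M$ is aspherical \cite{Deligne}. In general it implies that the intersection of $M$ with an eigenspace of a symmetry is aspherical whenever it is nonempty, see Corollary \ref{cor:eigenspace}.

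The proof compares $\tM$ with a lattice. Rotating a point of $M$ and watching its real part produces a periodic gallery of chambers. Lifted periodic galleries form a lattice, where fixed points are easy to find: one takes the join of an orbit. Models of this kind are due to Bessis \cite{BessisCyclic} and Haettel \cite{Haettel}, and a related use of fixed points appears in Bestvina \cite{Bestvina}. What we add is an equivariant way back. The first Fourier coefficient of a periodic gallery never lies on a hyperplane.

\begin{rmk} Applied to the restriction of a Coxeter arrangement to a flat, Theorem \ref{thm:fixed} concerns roots of $\full\, \full_I^{-1}$. These index the parabolic Deligne--Lusztig varieties of Digne and Michel \cite{DM}, who relate them to eigenspaces. We do not pursue that direction here. Nor do we treat non-real reflection groups, since the method needs chambers. \end{rmk}

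\subsection{Outline}

In \S\ref{sec:chambers} we recall the lattice of lifted chambers. In \S\ref{sec:fixed} we prove Theorem \ref{thm:fixed}. In \S\ref{sec:nested} we compute the centralizer of a nested twist in the pure braid group. These two chapters are independent of each other. They are combined in \S\ref{sec:proofs} to prove Proposition \ref{prop:easy} and Theorems \ref{thm:roots} and \ref{thm:loops}.

\section{Lifted chambers} \label{sec:chambers}

\subsection{Setup and notation}

From now on $\AC$ is a simplicial arrangement of linear hyperplanes in a nonzero Euclidean space $V_\R$. The symbols $V$, $\al_H$ and $M$ keep their meaning. The set of hyperplanes separating two chambers is $\Sep(C,C')$.

\begin{notation} Let $p \co \tM \to M$ be the universal cover, with deck group $P$. Let $\Gamma$ be the finite group of orthogonal maps preserving $\AC$, and let $G$ be the group of all lifts to $\tM$ of elements of $\Gamma$. We write $\bar g \in \Gamma$ for the image of $g \in G$. The flow $\varphi_\theta$ commutes with $G$, by uniqueness of path lifting. Put
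\[ \Delta = \varphi_1, \qquad \full = \Delta^2. \]
Thus $\Delta$ is a central element of $G$ lifting $-1$. \end{notation}

In the Coxeter case, $B$ is the preimage of $W$ in $G$. The conjugacy class of $\beta \in B$ corresponds to the image in $X$ of any path from a point $z$ to $\beta z$. Note that $\Delta$ lies in $B$ only when $-1 \in W$.

\begin{notation} Choose continuous functions $a_H \co \tM \to \R$ with $\al_H(pz) \in \R_{>0}\, e^{i\pi a_H(z)}$. Then $a_H(\varphi_\theta z) = a_H(z) + \theta$. The winding numbers of $b \in P$ are the integers
\[ r_b(H) = \tfrac12 \bigl( a_H(bz) - a_H(z) \bigr), \]
which do not depend on $z$. For $\beta \in G$ put $r_\beta = r_{\beta^n}/n$, for any $n \ge 1$ with $\beta^n \in P$. One has $r_{g\beta g^{-1}}(\bar g H) = r_\beta(H)$. \end{notation}

\subsection{The lattice}

A \emph{lifted chamber} is a connected component of $p^{-1}(M \cap V_\R)$. Let $\CC$ be the set of these. Each $c \in \CC$ maps homeomorphically to a chamber $\bar c$, and $a_H$ takes a constant integer value $a_H(c)$ on it. The group $P$ acts simply transitively on the lifts of each chamber.

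Given points $x \in C$ and $x' \in C'$ in two chambers, consider the path
\begin{equation} \label{eq:eta} \eta_{x,x'}(s) = (1-s)(1+is)\,x + s\,x', \qquad 0 \le s \le 1. \end{equation}
Its interior lies in the convex subset $V_\R + iC$ of $M$. We write $c \to c'$ if the lift of $\eta_{x,x'}$ starting in $c$ ends in $c'$, where $x \in \bar c$ and $x' \in \bar c'$. This does not depend on $x$ and $x'$. Along such an arrow $a_H$ goes up by one if $H \in \Sep(\bar c, \bar c')$, and is unchanged otherwise. Hence the transitive closure of $\to$ is a partial order $\le$ on $\CC$. It is preserved by $G$.

\begin{thm}[Deligne] \label{thm:deligne} The poset $\CC$ has the following properties.
\begin{enumerate}
\item It is a lattice: any two elements have a join $\vee$ and a meet $\wedge$.
\item One has $c \to c'$ if and only if $c \le c' \le \Delta c$. For $c', c''$ in the interval $[c, \Delta c]$, one has $c' \le c''$ if and only if $\Sep(\bar c, \bar c') \subset \Sep(\bar c, \bar c'')$.
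\item For any $c$ and $c'$, one has $c' \le \Delta^n c$ for all large $n$.
\end{enumerate}
\end{thm}

In current language, Theorem \ref{thm:deligne} says that the groupoid of galleries of a simplicial arrangement is a Garside groupoid, whose simple morphisms are the minimal galleries. This is the combinatorial part of \cite{Deligne}; see \cite{BessisCyclic, Foundations} for the terminology. The groupoid of galleries is the fundamental groupoid of $M$ based at the chambers \cite{Deligne, Salvetti}, with each wall crossing becoming a positive half turn. A minimal gallery from $C$ to $C'$ corresponds to the path \eqref{eq:eta}, since all its half turns can be made in the imaginary direction $ix$.

\section{Roots of the full twist} \label{sec:fixed}

In this chapter we show that $\tM$ is a retract up to homotopy of a lattice $\GC$, compatibly with both $G$ and the flow. We begin with the lattice.

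\subsection{Periodic galleries}

\begin{defn} A \emph{periodic gallery} is a nondecreasing, right continuous step function $\cb \co \R \to \CC$ such that $\cb(\theta + 1) = \Delta \cb(\theta)$. Let $\GC$ be the set of periodic galleries, with the metric
\[ d(\cb, \db) = \text{the measure of } \{\theta \in [0,1] \mid \cb(\theta) \ne \db(\theta)\}. \]
\end{defn}

Since $\Delta$ is an automorphism of the lattice $\CC$, pointwise join and meet make $\GC$ into a lattice. Both operations are $1$-Lipschitz in each variable. The group $G$ acts on values, and $\R$ acts by $(\tau_s \cb)(\theta) = \cb(\theta + s)$. These are commuting actions by isometric lattice automorphisms, and $\tau_1 = \Delta$.

The integer $\sum_H a_H(\cb(\theta))$ increases at every jump, and increases by $|\AC|$ over a period. So there are at most $|\AC|$ jumps per period, and $d(\tau_s \cb, \cb) \le |\AC|\, |s|$. In particular the action of $\R$ is continuous.

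\begin{lemma} \label{lem:bounded} For $\cb \in \GC$ and $K \subset \GC$ compact, there is some $N \ge 0$ such that $\tau_{-N}\cb \le \db \le \tau_N \cb$ for all $\db \in K$. \end{lemma}

\begin{proof} If $\db(\theta_0) \le \Delta^n \cb(\theta_0)$ for a single $\theta_0$, then monotonicity and periodicity give $\db \le \tau_{n+1}\cb$. The same holds with the two galleries exchanged. By Theorem \ref{thm:deligne}(3), this settles the case where $K$ is a point. Two galleries at distance less than one agree somewhere, so each lies between $\tau_{-1}$ and $\tau_1$ of the other. Now cover $K$ by finitely many open unit balls. \end{proof}

\begin{lemma} \label{lem:lattice} Let $f = \tau_{-\theta}\beta$ for some $\theta \in \R$ and $\beta \in G$, and suppose that $f$ has finite order on $\GC$. Then the fixed set $\GC^f$ is nonempty, and each of its compact subsets can be contracted to a point inside $\GC^f$. Moreover, $\GC$ is simply connected and locally path connected. \end{lemma}

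\begin{proof} The join $\cb$ of any $f$-orbit is fixed by $f$, and so is every $\tau_s\cb$. Given a compact $K \subset \GC^f$, choose $N$ as in Lemma \ref{lem:bounded}. Then
\[ (\db, s) \mapsto \db \vee \tau_s \cb, \qquad -N \le s \le N, \]
is a homotopy in $\GC^f$ from the inclusion of $K$ to a constant map. Taking $f = 1$ shows that $\GC$ is simply connected.

Now let $\cb, \db \in \GC$ be arbitrary. As $s$ increases from $0$, the path $\cb \vee (\db \wedge \tau_s \cb)$ goes from $\cb$ to $\cb \vee \db$ in finite time. It does not change the value at any point where $\cb$ and $\db$ agree. There is a similar path from $\db$ to $\cb \vee \db$. Both stay within distance $d(\cb,\db)$ of $\cb$, so open balls are path connected. \end{proof}

\subsection{From points to galleries}

Let $z \in \tM$, and suppose that no $a_H(z) + \theta$ lies in $\frac12 + \Z$. Then the real part of $e^{i\pi\theta} pz$ lies in a chamber $C$. The set $C + iV_\R$ is a convex open subset of $M$. The sheet above it which contains $\varphi_\theta z$ also contains exactly one lifted chamber, which we call $\kappa_z(\theta)$. Where it is defined, $\kappa_z(\theta)$ is locally constant in $(z,\theta)$, and
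\begin{equation} \label{eq:nearest} a_H(\kappa_z(\theta)) \text{ is the integer nearest to } a_H(z) + \theta. \end{equation}
Extend $\kappa_z$ to all $\theta$ by right continuity.

\begin{lemma} \label{lem:kappa} This defines a continuous map $\kappa \co \tM \to \GC$. It satisfies $\kappa_{gz} = g\kappa_z$ for $g \in G$, and $\kappa_{\varphi_s z} = \tau_s \kappa_z$. \end{lemma}

\begin{proof} The two equivariance statements are immediate from the definition. Together they give $\kappa_z(\theta+1) = \Delta\kappa_z(\theta)$.

We check that $\kappa_z$ increases at each jump. After moving $z$ along the flow, the jump occurs at $\theta = 0$. Write $pz = u + iv$ with $u, v$ real. For small $\delta > 0$ let
\[ x_\pm = \re(e^{\pm i\pi\delta} pz) = \cos(\pi\delta)\, u \mp \sin(\pi\delta)\, v. \]
Consider the path which goes straight from $x_-$ to $e^{-i\pi\delta}pz$, rotates to $e^{i\pi\delta}pz$, and then goes straight to $x_+$. It lifts to a path from $\kappa_z(-\delta)$ to $\kappa_z(\delta)$. We compare it with $\eta_{x_-,x_+}$. Given $H$, let $\al = \pm\al_H$ be positive on $x_-$. If $\al(u) \ne 0$, then $\al$ has positive real part along both paths. If $\al(u) = 0$, then $\al(v) > 0$, and $\al$ has positive imaginary part on the interior of both paths. The linear homotopy between the paths therefore stays in $M$, and $\kappa_z(-\delta) \to \kappa_z(\delta)$.

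Finally, suppose $z_n$ converges to $z$. For almost every $\theta$ we have $\kappa_{z_n}(\theta) = \kappa_z(\theta)$ once $n$ is large. By dominated convergence, $d(\kappa_{z_n}, \kappa_z)$ tends to zero. \end{proof}

\subsection{From galleries to points}

For a chamber $C$, let $m_C \in C$ be the sum of the unit vectors along its extreme rays. This choice is $\Gamma$-equivariant, and in particular $m_{-C} = -m_C$. Write $m_c = m_{\bar c}$. Define
\begin{equation} \label{eq:fourier} F \co \GC \to V, \qquad F(\cb) = \int_0^1 e^{-i\pi\theta}\, m_{\cb(\theta)} \, d\theta. \end{equation}
The integrand has period one, so any interval of length one may be used. The map $F$ is Lipschitz, and
\begin{equation} \label{eq:Fequivariant} F(g\cb) = \bar g F(\cb), \qquad F(\tau_s \cb) = e^{i\pi s} F(\cb). \end{equation}

\begin{lemma} \label{lem:fourier} The map $F$ takes values in $M$. For each $z \in \tM$, the segment from $pz$ to $F(\kappa_z)$ lies in $M$. \end{lemma}

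\begin{proof} Fix $H$ and $\cb$. The function $a_H(\cb(\theta))$ is integer valued and nondecreasing, and it goes up by exactly one over each period. So there is a unique $a \in \R$ such that it vanishes for $-\frac12 \le \theta + a < \frac12$. On this interval $\al_H(m_{\cb(\theta)})$ is positive. Integrating over it, we get
\[ \re\bigl( e^{-i\pi a} \al_H(F(\cb)) \bigr) = \int_{-1/2}^{1/2} \cos(\pi\theta)\, \al_H(m_{\cb(\theta - a)})\, d\theta > 0. \]
Thus $\al_H(F(\cb)) \ne 0$. When $\cb = \kappa_z$ we have $a = a_H(z)$ by \eqref{eq:nearest}. Then $\al_H(pz)$ and $\al_H(F(\kappa_z))$ both lie in the open half plane $\re(e^{-i\pi a}\,\cdot\,) > 0$. \end{proof}

\begin{prop} \label{prop:retract} There is a continuous map $\Phi \co \GC \to \tM$ and a homotopy $h_s$ from the identity of $\tM$ to $\Phi \circ \kappa$. Both are equivariant for $G$ and for $\R$. \end{prop}

\begin{proof} Lift the segment of Lemma \ref{lem:fourier} starting at $z$, and call the result $h_s(z)$. By Lemma \ref{lem:kappa}, equation \eqref{eq:Fequivariant} and uniqueness of path lifting, each $h_s$ commutes with $G$ and with the flow.

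By Lemma \ref{lem:lattice} and the lifting criterion, $F$ lifts to a map $\Phi \co \GC \to \tM$. Both $\Phi \circ \kappa$ and $h_1$ are lifts of $F \circ \kappa$, so after composing $\Phi$ with a deck transformation they are equal. For $g \in G$ and $s \in \R$, the maps $g^{-1}\Phi g$ and $\varphi_{-s}\Phi\tau_s$ are again lifts of $F$. They agree with $\Phi$ on the image of $\kappa$. Since $\GC$ is connected, they agree with $\Phi$ everywhere. \end{proof}

\subsection{Fixed points}

\begin{proof}[Proof of Theorem \ref{thm:fixed}] Let $Y$ be the set in question, and let $f = \tau_{-m/n}\beta$ act on $\GC$. Then $f^n = \tau_{-m}\Delta^m = 1$. Equivariance gives
\[ \kappa(Y) \subset \GC^f, \qquad \Phi(\GC^f) \subset Y, \qquad h_s(Y) \subset Y. \]
By Lemma \ref{lem:lattice}, $Y$ is nonempty. The inclusion of a compact subset of $Y$ is homotopic, via $h_s$, to a map which factors through $\GC^f$. By Lemma \ref{lem:lattice} again, it is null-homotopic in $Y$. So $Y$ is weakly contractible.

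Let $E$ be the $e^{i\pi m/n}$-eigenspace of $\bar\beta$. For $z \in p^{-1}(E \cap M)$ there is a unique $b \in P$ with $\beta z = b\varphi_{m/n}z$, and it is locally constant in $z$. The set $Y$ is the locus where $b = 1$. Hence $Y$ is a manifold, and it is contractible by Whitehead's theorem. \end{proof}

\begin{cor} \label{cor:eigenspace} Let $E \subset V$ be an eigenspace of an element of $\Gamma$. If $E \cap M$ is nonempty, then it is aspherical, and its fundamental group injects into $P$. \end{cor}

\begin{proof} Let the element be $w$, of order $n$, and write the eigenvalue as $e^{i\pi m/n}$ with $m$ even. Pick $z$ above $E \cap M$, and let $\beta$ be the lift of $w$ with $\beta z = \varphi_{m/n}z$. The deck transformation $\varphi_{-m}\beta^n$ fixes $z$, so it is trivial. By the proof above, the component of $p^{-1}(E \cap M)$ through $z$ is contractible. \end{proof}

\section{Nested twists} \label{sec:nested}

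A root of a nested twist commutes with it. Our next task is to show that anything commuting with a nested twist must respect its layers.

\subsection{Flags of flats} \label{subsec:flags}

A \emph{flat} is an intersection of hyperplanes of $\AC$. Fix a flag of flats $0 = L_0 \subsetneq \dots \subsetneq L_k = V_\R$, and define $V_j$ as in \S\ref{subsec:formal}. Say that $H$ has \emph{level} $j$ if it contains $L_{j-1}$ but not $L_j$. The hyperplanes of level $j$ cut out an arrangement in $L_j \cap L_{j-1}^\perp$. It is simplicial, because faces of a simplicial cone and its projections along faces are simplicial cones. Let $M_j \subset V_j$ be the complexified complement, with fundamental group $P_j$ and full twist $\full_j$. Set
\[ M_\bullet = M_1 \times \dots \times M_k. \]

We map $M_\bullet$ to $M$ by placing the factors at very different scales. Say that $\ep \in \R_{>0}^k$ is \emph{admissible} for $x \in M_\bullet$ if
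\[ \Bigl| \sum_{l > j} \ep_l\, \al_H(x_l) \Bigr| < \ep_j\, |\al_H(x_j)| \qquad \text{for all $j$ and all $H$ of level $j$.} \]
This condition is open in $(x,\ep)$, and for fixed $x$ it defines a nonempty convex set. A partition of unity gives a continuous admissible function $\ep(x)$. By averaging, we make it invariant under the stabilizer of the flag in $\Gamma$, and under the unit circle acting diagonally. Put
\[ \iota \co M_\bullet \to M, \qquad \iota(x) = \sum_j \ep_j(x)\, x_j. \]
Admissibility implies
\begin{equation} \label{eq:halfplane} \re \frac{\al_H(\iota x)}{\al_H(x_j)} > 0 \qquad \text{for $H$ of level $j$,} \end{equation}
so $\iota$ does land in $M$. It is equivariant for both of the groups just mentioned, and it sends real points to real points. By convexity, any two admissible functions give homotopic maps. We choose $\iota$ for one flag in each $\Gamma$-orbit, and transport it to the others.

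\begin{notation} A lift $\ti \co \prod \tM_j \to \tM$ of $\iota$ determines a homomorphism $\iota_* \co \prod P_j \to P$, by $\ti \circ h = \iota_*(h) \circ \ti$. Changing the lift conjugates $\iota_*$. For integers $\nu_1 < \dots < \nu_k$, write
\[ b_\nu = \iota_*(\full_1^{\nu_1}, \dots, \full_k^{\nu_k}). \]
\end{notation}

Equivariance for the circle gives $\iota_*(\full_1, \dots, \full_k) = \full$. By \eqref{eq:halfplane}, the winding number of $\iota_*(h_1, \dots, h_k)$ around a hyperplane of level $j$ is that of $h_j$. For $b_\nu$ it is $\nu_j$.

\begin{prop} \label{prop:centralizer} The homomorphism $\iota_*$ is injective, and its image is the centralizer of $b_\nu$ in $P$. \end{prop}

The proof is completed in \S\ref{subsec:manyflats}. For Coxeter arrangements, the case $k = 2$ is closely related to the results of Paris \cite{Paris} and Godelle \cite{Godelle} on normalizers of parabolic subgroups. Our argument uses the lattice of positive conjugates of a braid, a standard device in Garside theory; see for instance \cite{CGGW}.

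\begin{rmk} Some hypothesis on the arrangement is needed. Four generic planes in $\C^3$ have a complement with abelian fundamental group. Their restriction to one of the planes consists of three lines, whose complement has nonabelian fundamental group. \end{rmk}

\subsection{A single flat} \label{subsec:oneflat}

In this section $k = 2$ and $L = L_1$. Say that a chamber of $\AC$ \emph{borders} $L$ if one of its faces spans $L$. That face is a chamber of the first factor, and the chambers of $\AC$ around it correspond to the chambers of the second factor. Thus $\iota$ gives a bijection from pairs of chambers to chambers bordering $L$. By \eqref{eq:halfplane}, a hyperplane of level $j$ separates two such chambers exactly when it separates their $j$-th components.

Let $\CC_\bullet = \CC_1 \times \CC_2$ be the product of the two lattices of lifted chambers, with $\Delta$ acting diagonally. The lift $\ti$ induces a map $\CC_\bullet \to \CC$ which commutes with $\Delta$.

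\begin{lemma} \label{lem:local} The map $\ti \co \CC_\bullet \to \CC$ preserves order. For each $e \in \CC_\bullet$, it restricts to an isomorphism of posets
\[ [e, \Delta e] \longrightarrow \{ c \in [\ti e, \Delta \ti e] \mid \bar c \text{ borders } L \}. \]
\end{lemma}

\begin{proof} Suppose that $e' \in [e, \Delta e]$. Then $e$ is joined to $e'$ by the lift of a path $(\eta_{x_1,x_1'}, \eta_{x_2,x_2'})$. For small $\delta > 0$ the constant vector $(1,\delta)$ is admissible along this whole path. Deforming $\ep$ to it changes the image path by a homotopy which keeps the endpoints inside their chambers. The new image is exactly $\eta_{x_1 + \delta x_2,\, x_1' + \delta x_2'}$. Hence $\ti e \to \ti e'$, and $\ti$ preserves order. The second claim follows from Theorem \ref{thm:deligne}(2) and the description of separating hyperplanes above. \end{proof}

\begin{lemma} \label{lem:support} Let $b \in P$. Suppose that $r_b(H) > 0$ when $H \supset L$, and that $r_b(H) = 0$ otherwise. Then
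\[ \CC(b) = \{ c \in \CC \mid c \le bc \} \]
is closed under $\vee$, $\wedge$ and $\Delta^{\pm 1}$. If it meets $\ti(\CC_\bullet)$, then it is contained in $\ti(\CC_\bullet)$. \end{lemma}

\begin{proof} The first claim holds because $b$ and $\Delta$ are commuting automorphisms of the lattice.

Next we show that $\bar c$ borders $L$ for every $c \in \CC(b)$. A chain of arrows from $c$ to $bc$ refines to a gallery of adjacent chambers, which starts at $\bar c$ and crosses each $H$ exactly $2r_b(H)$ times. So the hyperplanes it crosses are precisely those containing $L$. Let $L' \supset L$ be the intersection of the walls of $\bar c$ which contain $L$. Since $\bar c$ is simplicial, $L'$ is spanned by a face $A$ of $\bar c$.

We claim that each chamber $C$ of the gallery has $A$ as a face, and that each wall of $C$ containing $L$ also contains $A$. This holds for $\bar c$. Suppose it holds for $C$, and let the next chamber $C'$ lie across the wall $H_0$. Then $H_0$ contains $L$, hence $A$, so $A$ is a face of $C'$. Let $H' \ne H_0$ be a wall of $C'$ containing $L$. As $C'$ is simplicial, $H' \cap H_0$ is spanned by a face of the facet shared by $C$ and $C'$. Therefore $H' \cap H_0 = H \cap H_0$ for some wall $H$ of $C$. This wall contains $L$, hence $A$, and so $H' \supset A$. The claim follows.

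Consequently every hyperplane crossed by the gallery contains $L'$. These hyperplanes intersect in $L$, so $L' = L$ and $\bar c$ borders $L$.

Now suppose that $c \to c'$, with both in $\CC(b)$. If $c$ is in the image of $\ti$, then so is $c'$, by Lemma \ref{lem:local}. If $c'$ is in the image, the same reasoning applies to $c' \to \Delta c$, so $\Delta c$ and $c$ are in the image. It remains to see that $\CC(b)$ is connected by arrows. Any two of its elements have a join in $\CC(b)$. If $c \le c'$ lie in $\CC(b)$, then so do the elements $c_l = c' \wedge \Delta^l c$. They satisfy $c_l \le c_{l+1} \le \Delta c_l$, and they run from $c_0 = c$ to $c'$ in finitely many steps. \end{proof}

\begin{lemma} \label{lem:injective} The map $\ti \co \CC_\bullet \to \CC$ is injective. So is $\iota_* \co P_1 \times P_2 \to P$. \end{lemma}

\begin{proof} Let $b = \iota_*(1, \full_2)$. Since $\ti$ preserves order, its image lies in $\CC(b)$. By Lemma \ref{lem:support} the image equals $\CC(b)$, so it is a sublattice. Its intersection with $[\ti e, \Delta \ti e]$ is then a sublattice too. By Lemma \ref{lem:local}, it follows that $\ti$ preserves the meet of any two elements of an interval $[e, \Delta e]$.

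We deduce that
\begin{equation} \label{eq:head} \ti(e \wedge \Delta e_0) = \ti e \wedge \Delta \ti e_0 \qquad \text{whenever } e_0 \le e. \end{equation}
Put $e_l = e \wedge \Delta^l e_0$ and $c_l = \ti e_l$, and choose $n \ge 1$ with $e_n = e$. For $l \ge 1$, the elements $e_{l+1}$ and $\Delta e_{l-1}$ lie in $[e_l, \Delta e_l]$, and their meet is $e_l$. Hence $c_{l+1} \wedge \Delta c_{l-1} = c_l$. We prove $c_n \wedge \Delta c_{l-1} = c_l$ by descending induction on $l$. It is clear for $l = n$, and for $l < n$ we have
\[ c_n \wedge \Delta c_{l-1} = c_n \wedge \Delta c_l \wedge \Delta c_{l-1} = c_{l+1} \wedge \Delta c_{l-1} = c_l. \]
The case $l = 1$ is \eqref{eq:head}.

Suppose that $\ti e = \ti e'$, and take $e_0 = e \wedge e'$. By \eqref{eq:head} and Lemma \ref{lem:local}, we have $e \wedge \Delta e_0 = e' \wedge \Delta e_0$. This element lies below both $e$ and $e'$, so it is $e_0$. If $e \ne e_0$, the first nontrivial arrow in a chain from $e_0$ to $e$ would contradict $e \wedge \Delta e_0 = e_0$. So $e = e_0$, and likewise $e' = e_0$.

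Finally, if $\iota_*(h) = 1$ then $\ti(he) = \ti e$ for every $e$. Thus $he = e$, and $h = 1$. \end{proof}

\begin{lemma} \label{lem:commute} Let $u \in P_2$ have all its winding numbers positive, and suppose that $e_2 \le u e_2$ for some $e_2 \in \CC_2$. Then the centralizer of $b = \iota_*(1,u)$ in $P$ lies in the image of $\iota_*$. \end{lemma}

\begin{proof} Let $e = (e_1, e_2)$ for any $e_1 \in \CC_1$. Then $\ti e \in \CC(b)$, so $\CC(b)$ is contained in the image of $\ti$ by Lemma \ref{lem:support}. If $g \in P$ commutes with $b$ then it preserves $\CC(b)$, and $g \ti e = \ti e'$ for some $e'$. Since $g$ is pure, $e$ and $e'$ lie over the same pair of chambers. Write $e' = he$ with $h \in P_1 \times P_2$. Then $g$ and $\iota_*(h)$ agree on $\ti e$, so they are equal. \end{proof}

\subsection{Longer flags} \label{subsec:manyflats}

\begin{proof}[Proof of Proposition \ref{prop:centralizer}] We use induction on $k$, and prove at the same time that
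\begin{equation} \label{eq:positive} \text{if $\nu_1 \ge 0$, then $c \le b_\nu c$ for some $c \in \CC$.} \end{equation}
When $k = 1$, the map $\iota$ is homotopic to the identity and $b_\nu = \full^{\nu_1}$ is central, so everything is clear.

Let $k > 1$. The flag $0 \subset L_1 \subset V_\R$ gives a map $\iota' \co M_1 \times M' \to M$, where $M'$ is the complement for the hyperplanes containing $L_1$. The rest of the flag gives $\iota'' \co M_2 \times \dots \times M_k \to M'$. The composite $\iota' \circ (1 \times \iota'')$ comes from an admissible function, so it is homotopic to $\iota$. For suitable lifts we thus have $\iota_* = \iota'_* \circ (1 \times \iota''_*)$. This is injective, by Lemma \ref{lem:injective} and induction. Moreover
\[ b_\nu = \full^{\nu_1} \cdot \iota'_*(1,u), \qquad u = \iota''_*(\full_2^{\nu_2 - \nu_1}, \dots, \full_k^{\nu_k - \nu_1}). \]
All winding numbers of $u$ are positive, and $u$ satisfies \eqref{eq:positive} by induction. Lemma \ref{lem:local} then gives \eqref{eq:positive} for $b_\nu$.

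Since $\full$ is central, Lemma \ref{lem:commute} places the centralizer of $b_\nu$ inside the image of $\iota'_*$. As $\iota'_*$ is injective, this centralizer is the image of $P_1 \times Z_{\pi_1(M')}(u)$. By induction the second factor is the image of $\iota''_*$. \end{proof}

\section{Algebraic braids} \label{sec:proofs}

We return to the arrangement of a finite Coxeter group $W$.

\subsection{Standard loops} \label{subsec:standard}

Let $r$ be flagged, with values $\nu_1 < \dots < \nu_k$. Its flats $L_j$ form a flag, and $H$ has level $j$ exactly when $r(H) = \nu_j$. Define a flow on $M_\bullet$ by
\[ \psi_\theta(x) = (e^{2\pi i \nu_1 \theta} x_1, \dots, e^{2\pi i \nu_k \theta} x_k). \]
If $w$ preserves $r$, then $\SC(w,r) = \{x \in M_\bullet \mid wx = \psi_1 x\}$. For $x$ in this set, the path
\begin{equation} \label{eq:standard} \lambda_x(\theta) = \iota(\psi_\theta x), \qquad 0 \le \theta \le 1, \end{equation}
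runs from $\iota x$ to $w \iota x$, and so projects to a loop in $X$. Since $\iota$ is equivariant and $W$ acts freely on $M$, the group $W_{w,r}$ acts freely on $\SC(w,r)$. The loop depends only on the orbit of $x$. This defines the map $\lambda$ of Theorem \ref{thm:loops}.

\begin{proof}[Proof of Proposition \ref{prop:easy}] Let $\gamma$ have datum $(w,r)$. By \eqref{eq:datum}, the function $r$ is $w$-invariant. The coefficient $\gamma_{\nu_j}$ lies in $L_j \otimes \C$, and on no hyperplane with $r(H) = \nu_j$. So $r$ is flagged, and the projections $x_j \in V_j$ of the $\gamma_{\nu_j}$ form a point $x \in \SC(w,r)$. Conversely, for $x \in \SC(w,r)$ the series $\sum x_j t^{\nu_j}$ has datum $(w,r)$.

Truncate $\gamma$ beyond the exponent $\nu_k$, and substitute $t^\nu = \rho^\nu e^{2\pi i \nu\theta}$ for $0 \le \theta \le 1$. If $H$ has level $j$, the value of $\al_H$ on this path is
\[ \rho^{\nu_j} e^{2\pi i \nu_j \theta} \al_H(x_j)\, (1 + o(1)) \qquad \text{as } \rho \to 0, \]
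uniformly in $\theta$. By \eqref{eq:halfplane}, for small $\rho$ the linear homotopy from this path to $\lambda_x$ stays in $M$. It preserves the condition that the endpoint is $w$ times the starting point. So the braid of $\gamma$ is the class of $\lambda_x$.

The space $\SC(w,r)$ is a nonempty Zariski open subset of a complex vector space. It is connected, so this class depends only on $(w,r)$. Conversely, let a lift of $\lambda_x$ run from $z$ to $\beta z$. Then $\bar\beta = w$. If $w^n = 1$, then $\beta^n$ is represented by \eqref{eq:standard} with $0 \le \theta \le n$, which has winding numbers $nr$. So $r_\beta = r$, and the conjugacy class of $\beta$ determines the $W$-orbit of $(w,r)$. \end{proof}

Suppose that $w = 1$, so that the $\nu_j$ are integers and $\SC(1,r) = M_\bullet$. The class of $\lambda_x$ is then that of $b_\nu$. Take $x$ real. The chamber containing $\iota x$ has a face spanning each $L_j$, and after translating by $W$ it is the fundamental chamber. Then $L_j$ is the fixed space of $W_{I_j}$, for a chain $S = I_0 \supsetneq \dots \supsetneq I_k = \emptyset$. The element $\iota_*(1, \dots, 1, \full_{j+1}, \dots, \full_k)$ is the loop which rotates a small normal vector to $L_j$ through a full turn, namely $\full_{I_j}$. Hence
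\begin{equation} \label{eq:bnu} b_\nu = \full_{I_0}^{\nu_1}\, \full_{I_1}^{\nu_2 - \nu_1} \cdots \full_{I_{k-1}}^{\nu_k - \nu_{k-1}}. \end{equation}
Every chain and every increasing sequence of integers occurs. This recovers the description in \cite{JKLT}: the pure algebraic braids are the conjugates of nested twists.

\subsection{Extracting roots}

Fix a flagged function $r$, and form the fiber product
\[ N = \{ (x,z) \in M_\bullet \times \tM \mid \iota x = pz \}. \]
It is a principal $P$-bundle over $M_\bullet$. Every braid whose image in $W$ preserves $r$ acts on $N$. The flow $\psi_\theta$ lifts to $N$ and commutes with these braids. For such a braid $\beta$, put
\[ Y_\beta = \{ y \in N \mid \beta y = \psi_1 y \}. \]
Explicitly, $(x,z)$ lies in $Y_\beta$ when $x \in \SC(\bar\beta, r)$ and the lift of $\lambda_x$ starting at $z$ ends at $\beta z$. By the previous section, a braid $\beta$ with $r_\beta = r$ is algebraic if and only if $Y_\beta \ne \emptyset$.

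\begin{prop} \label{prop:main} Suppose that $\beta^n$ is algebraic for some $n \ge 1$. Then $r = r_\beta$ is flagged, and $Y_\beta$ is nonempty and contractible. \end{prop}

\begin{proof} Positive powers of algebraic braids are algebraic, so we may assume that $\beta^n$ is pure. Then $nr = r_{\beta^n}$ is flagged and integer valued. Hence $r$ is flagged, with the same flag and the same space $N$. It is preserved by $\bar\beta$. The flow attached to $nr$ is $\psi_{n\theta}$, so our hypothesis says that
\[ N' = \{ y \in N \mid \beta^n y = \psi_n y \} \]
is nonempty. Since $\psi_n$ covers the identity of $M_\bullet$, it agrees on each component of $N$ with a unique element of $P$. Thus $N'$ is a union of components.

Let $N_0$ be one of them. Because $\iota_*$ is injective, $N_0$ is a universal cover of $M_\bullet$, and we identify it with $\prod \tM_j$. Use the projection $N_0 \to \tM$ as the lift $\ti$. The stabilizer of $N_0$ in $P$ is the image of $\iota_*$. On $N_0$ we have
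\[ \psi_\theta = (\varphi_{2\nu_1\theta}, \dots, \varphi_{2\nu_k\theta}), \]
and therefore $\beta^n = b_{n\nu}$. Any component of $N$ has the form $gN_0$ with $g \in P$, and there $\psi_n$ acts as $g\beta^n g^{-1}$. So $gN_0 \subset N'$ only if $g$ centralizes $b_{n\nu}$. By Proposition \ref{prop:centralizer}, this forces $gN_0 = N_0$. We conclude that $N' = N_0$.

The set $N'$ contains $Y_\beta$ and is preserved by $\beta$. On $N' = \prod \tM_j$, the braid $\beta$ lifts the product of the restrictions of $\bar\beta$ to the $V_j$. So it is a product $(\beta_1, \dots, \beta_k)$ of lifts of orthogonal symmetries, and $\beta_j^n = \varphi_{2n\nu_j}$. Now
\[ Y_\beta = \prod_{j=1}^k \{ z \in \tM_j \mid \beta_j z = \varphi_{2\nu_j} z \}, \]
and each factor is nonempty and contractible by Theorem \ref{thm:fixed}. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}] Clearly (1) implies (2), and Proposition \ref{prop:main} gives the converse. Conditions (2) and (3) are equivalent by \eqref{eq:bnu}, after passing to a pure power. \end{proof}

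\subsection{Centralizers}

\begin{proof}[Proof of Theorem \ref{thm:loops}] Let $B_{w,r}$ be the preimage of $W_{w,r}$ in $B$. It contains $Z = Z_B(\beta)$, since anything commuting with $\beta$ fixes its datum. The part of $N$ above $\SC(w,r)$ is a principal $B_{w,r}$-bundle over the connected manifold $\SC(w,r)/W_{w,r}$. It is the disjoint union of the open and closed sets $Y_{\beta'}$, as $\beta'$ runs over the lifts of $w$, and $gY_{\beta'} = Y_{g\beta' g^{-1}}$. By Proposition \ref{prop:main}, $Y_\beta$ is a contractible component of this bundle. Its stabilizer is $Z$. Hence
\[ \SC(w,r)/W_{w,r} = Y_\beta/Z \]
is aspherical with fundamental group $Z$. The exact sequence is that of the covering $\SC(w,r) \to \SC(w,r)/W_{w,r}$.

Let $\Omega_\beta$ be the space of paths in $\tM$ whose endpoint is $\beta$ times their starting point. It is contractible, because $\tM$ is. It is a principal $Z$-bundle over the component of $\Lambda X$ determined by $\beta$. Sending $(x,z)$ to the lift of $\lambda_x$ starting at $z$ gives a $Z$-equivariant map $Y_\beta \to \Omega_\beta$, which induces $\lambda$ on the quotients. So $\lambda$ is a weak equivalence onto that component. Both spaces have the homotopy type of a CW complex \cite{Milnor}, so it is a homotopy equivalence. \end{proof}

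\end{document}
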